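\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\WW}{\mathcal W}
\newcommand{\CC}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\so}{\mathsf s}
\newcommand{\ta}{\mathsf t}
\newcommand{\bA}{\mathbf A}
\DeclareMathOperator{\spec}{Spec}
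\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{On torsors under abelian varieties and their wild fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field with algebraically closed residue field of characteristic $p>0$, and let $X_K$ be a torsor under an abelian variety $A_K$ of dimension $g$. Assume that $A_K$ is tamely ramified, which is automatic if $p>2g+1$; the torsor may be arbitrarily wild. We show that $X_K$ has a projective regular model with strict normal crossings. For $A_K$ semistable, we describe the special fibre and compute the canonical class from Shafarevich's pairing, by an analogue of Serre's mass formula. We deduce a canonical bundle formula for abelian fibrations over curves, and an effective Iitaka fibration theorem whose bound depends only on $g$.
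\end{abstract}

\section*{Introduction}
The subject of this paper is the multiple fibres of fibrations in abelian varieties in positive or mixed characteristic. Throughout, $\OO_K$ is a complete discrete valuation ring with uniformizer $\pi$, fraction field $K$ and algebraically closed residue field $k$ of characteristic $p>0$, and $S:=\spec(\OO_K)$. We fix an abelian variety $A_K$ of dimension $g$ and a torsor $X_K$ under $A_K$. The \emph{index} of $X_K$ is the gcd of the degrees of its closed points.

Let us first review the case $g=1$. Let $X$ be the minimal regular model of $X_K$ and write its special fibre as $X_k=eF$, with $e$ the index. Liu, Lorenzini and Raynaud proved that $F$ has the Kodaira type of $A_K$ (\cite{LLR}, 6.6). A N\'eron differential has divisor $\chi F$ for some integer $\chi$, which is the local term of the canonical bundle formula of Bombieri and Mumford \cite{BM}. One has $\chi=e-1$ if $p\nmid e$, but $\chi$ is larger for a \emph{wild} fibre. Following unpublished work of Raynaud, Bertapelle and Tong \cite{BT} express $\chi$ through a Herbrand function, and they connect the Picard group of $X$ with Shafarevich's pairing. Globally, Katsura and Ueno \cite{KU} showed that wild fibres do not destroy the boundedness of pluricanonical maps: on an elliptic surface $V$ of Kodaira dimension one, $|rK_V|$ defines the fibration for every $r\geq14$.

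Much less is known for $g>1$. When $A_K$ has good reduction, Raynaud constructed a regular model of $X_K$ as a quotient by a finite flat equivalence relation (\cite{Ray}; \cite{LLR}, 8.1), and Gabber and Lodh \cite{GL} determined when it is log smooth. For the trivial torsor, projective regular models are due to K\"unnemann \cite{Ku} if $A_K$ is semistable, and to Bellardini and Smeets \cite{BS} if $A_K$ is \emph{tamely ramified}, \emph{i.e.}, becomes semistable over a tame extension. These last models come from log smooth ones, and a torsor need not have a log smooth model (see the introduction of \cite{BS}). Our first result treats all torsors.

\begin{theoremA}[See \ref{thm.model}, \ref{cor.tame} and \ref{thm.can}]
If $A_K$ is tamely ramified, for instance if $p>2g+1$, then $X_K$ has a projective regular model whose reduced special fibre has strict normal crossings. If $A_K$ is semistable and $X_K$ has index $e$, there is such a model $X$ with the following properties.
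\begin{itemize}
\item[(i)] $X_k=eF$, where $F$ is the quotient of the special fibre of a Mumford model of $A_L$, for some $L/K$ of degree $e$, by a free action of a group scheme of order $e$.
\item[(ii)] A N\'eron differential, viewed as a section of $\omega_{X/S}$, has divisor $(1+w)X_k-X_{k,\mathrm{red}}$ for a rational number $w=w(X_K)\geq0$.
\end{itemize}
\end{theoremA}

For $g=1$ one has $\chi=e-1+ew$, so $w$ measures the wildness of the fibre. Our second result determines it. Let $A'_K$ be the dual abelian variety. Shafarevich's pairing attaches to $X_K$ a character $\xi_X$ of the fundamental group of the pro-algebraic group $\bA'(K)$. We call \emph{Swan conductor} of $X_K$ the least integer $m\geq0$ such that $\xi_X$ vanishes on the fundamental group of the congruence subgroup of level $m+1$.

\begin{theoremB}[See \ref{thm.mass} and \ref{thm.bounds}]
Let $A_K$ be semistable, and let $X_K$ have index $e$ and Swan conductor $m$.
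\begin{itemize}
\item[(i)] Among the Eisenstein polynomials of degree $e$, those defining an extension $L/K$ with $\xi_X\circ\Nm_{L/K}=0$ form a subset of codimension exactly $ew$.
\item[(ii)] One has $(1-1/p)^2\,m\leq w\leq m$ and $p^{2gm}w\in\Z$.
\end{itemize}
\end{theoremB}

By (ii), for fixed $g$ the numbers $w$ satisfy the descending chain condition, even when $p$ varies. This is what the global problem requires.

\begin{theoremC}[See \ref{thm.cbf} and \ref{thm.iitaka}]
For every $g$ there is an integer $M(g)>0$ with the following property. Let $f\colon V\to C$ be a morphism from a smooth projective variety onto a smooth curve, over an algebraically closed field of characteristic $p>0$. Assume that the generic fibre is a torsor under an everywhere tamely ramified abelian variety of dimension $g$; the tameness is automatic if $p>2g+1$. If $\kappa(V)=1$, then for every positive multiple $r$ of $M(g)$ the map defined by $|rK_V|$ is $f$ followed by an embedding of $C$.
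\end{theoremC}

No condition is imposed on the multiple fibres, and $M(g)$ does not depend on $p$. In characteristic $0$ this statement is due to Fujino and Mori \cite{FM}; it is a case of the effective Iitaka fibration conjecture, a proof of which in that characteristic is announced in \cite{OAI}. For canonical bundle formulas in characteristic $p$ under other hypotheses, see \cite{Wi} and \cite{Ben}. We do not treat wildly ramified $A_K$, which occur only for $p\leq2g+1$.

The construction of $X$ adapts Raynaud's quotient to Mumford models. Such a model over $\OO_L$ is not defined over $\OO_K$, so Raynaud's groupoid does not act on it. It does act once we adjoin the ratio of the two uniformizers, as in the logarithmic products of Kato and Saito \cite{KS}. The main point is that the action is free when $[L:K]$ is minimal. The groupoid has an inertia group scheme, finite but not flat, and $w$ is its normalized length. Theorem~B~(i) is modelled on Serre's mass formula \cite{SeM} (see \cite{Ya} for a motivic version). The link between ramification, norms and duality used in (ii) goes back to McCallum \cite{Mc}.

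The first section collects known facts. The groupoid is studied in the second section and the models are built in the third. The last two sections prove Theorems~B and~C.

\section{Mumford models and Shafarevich's pairing}
In this section we fix notation and recall the results to be used. The length of a module is written $\ell(\cdot)$.

\subsection{Differents}
A finite extension $L/K$ is totally ramified. If it is separable, let $d_L$ be the exponent of its different, and put
\[
\delta(L/K):=\frac{d_L-[L:K]+1}{[L:K]} .
\]
A \emph{splitting field} of $X_K$ is a finite separable extension $L$ with $X_K(L)\neq\emptyset$.

\begin{lemma}\label{lem.point}
Let $Y$ be a regular flat $S$-scheme of finite type whose generic fibre is smooth of pure dimension $g$. Let $E$ be a component of $Y_k$ of multiplicity $e$, and let $j$ be the order of $\Fitt_g(\Omega_{Y/S})$ along $E$. Then $Y_K$ has a point in a separable extension $L$ with $[L:K]=e$ and $d_L=j$.
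\end{lemma}
\begin{proof}
At a general closed point of $E$, choose regular parameters $u,x_1,\dots,x_g$ with $E=\{u=0\}$. The completed local ring is $\OO_K[[u,x]]/(\Psi)$, where $\Psi=\pi-u^e\cdot(\text{unit})$, and the partial derivatives of $\Psi$ generate $(u^j)$ in it. Replacing one $x_i$ by $x_i-u$ if necessary, we may assume that $\partial\Psi/\partial u$ is a generator. Take $\OO_L=\OO_K[[u]]/(\Psi(u,0))$.
\end{proof}

\subsection{Mumford models}\label{sec.mumford}
Unless otherwise stated, $A_K$ is semistable until the end of Section~\ref{sec.comp}. Let $G$ be its semi-abelian model, $\omega_G$ the module of invariant $1$-forms, and $\omega$ a generator of $\bigwedge^g\omega_G$. We refer to \cite{FC}, II--III, and \cite{Ku}, \S\S~2--3, for what follows.

The Raynaud extension $0\to T\to\widetilde G\to B\to0$ has the same formal completion as $G$, and $A_K$ is the analytic quotient of $\widetilde G_K$ by a lattice $\Lambda$. Let $N$ be the cocharacter group of the split torus $T$. The valuation with $v(\pi)=1$ embeds $\Lambda$ in $N$ and induces a Galois invariant homomorphism
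\[
\trop\colon A_K(\overline K)\longrightarrow N_\Q/\Lambda .
\]
Let $L/K$ have degree $e$ and uniformizer $\varpi$, and put $U:=\spec(\OO_L)$. The N\'eron model $\NN$ of $A_L$ has identity component $G_U$ and component group $\Phi_L=e^{-1}N/\Lambda$. A $\overline K$-point extends to an integral point of $\NN$ if and only if its image under $\trop$ lies in $\Phi_L$.

Fix a polarization of $A_K$ and a rational triangulation $\Sigma$ of $N_\R$ such that:
\begin{itemize}
\item[(a)] $\Sigma$ is invariant under translation by $e^{-1}N$, and no simplex meets one of its non-trivial translates;
\item[(b)] the cones over $e\sigma\times\{1\}$, for $\sigma\in\Sigma$, are smooth in the lattice $N\oplus\Z$;
\item[(c)] $\Sigma$ admits a polarization function for a multiple of the polarization.
\end{itemize}
Such a $\Sigma$ exists, and it may be chosen invariant under a finite group of automorphisms of these data. Indeed, one applies \cite{Ku}, 3.3, with period lattice $e^{-1}N$ and a multiple of the quadratic form of the polarization, and then passes to the barycentric subdivision.

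Write $\widetilde G=\spec_B\bigoplus_{\alpha}\mathcal L_\alpha$, with $\alpha$ running over the characters of $T$. For $\sigma\in\Sigma$, let $a_\sigma(\alpha)$ be the least integer $a$ such that $a/e+\alpha\geq0$ on $\sigma$, and put
\begin{equation}\label{eq.chart}
V_\sigma:=\spec_{B_U}\bigoplus_\alpha\mm_L^{a_\sigma(\alpha)}\otimes_{\OO_K}\mathcal L_\alpha .
\end{equation}
Glue the formal completions of the $V_\sigma$ and divide by $\Lambda$. The result is the completion of a projective regular model $P$ of $A_L$, the \emph{Mumford model}. Let $P_0:=\dv(\varpi)$ and let $P_{\mathrm{red}}$ be its support. The following properties can be read off the charts.
\begin{itemize}
\item[(P1)] $P_{\mathrm{red}}$ has strict normal crossings, with strata indexed by $\Sigma/\Lambda$. The smooth locus of $P/U$ is $\NN$.
\item[(P2)] The group $\NN$ acts on $P$ and permutes the strata through the free action of $\Phi_L$ on $\Sigma/\Lambda$.
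\item[(P3)] As a section of $\omega_{P/U}$, the form $\omega$ has divisor $P_0-P_{\mathrm{red}}$.
\item[(P4)] For $L'\supset L$, the normalization of $P\otimes\OO_{L'}$ is given by the same construction over $L'$ with the same $\Sigma$. It is preserved by translation by any $a\in A_K(L')$ with $\trop(a)\in\Phi_L$.
\end{itemize}

\subsection{Shafarevich's pairing}\label{sec.sha}
Let $G'$ be the semi-abelian model of $A'_K$, and let $\bA'(K)$ be $G'(\OO_K)$ with its pro-algebraic structure in the sense of \cite{SeP}. For $n\geq1$, let $\bA'_n(K)$ be the kernel of reduction modulo $\pi^n$. These groups are connected, and $\pi_1$ is exact on short exact sequences of connected groups. By theorems of B\'egueri, Bester and Bertapelle (\cite{Beg}, \cite{Bes}, \cite{Ber}; see also \cite{Su}), there is an isomorphism
\[
\mathrm H^1(K,A_K)\stackrel{\sim}{\longrightarrow}\Hom\bigl(\pi_1(\bA'(K)),\Q/\Z\bigr),\qquad[X_K]\mapsto\xi_X .
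\]
It exists for every abelian variety and is functorial.

Let $L/K$ be finite separable. The map from $A_K$ to the Weil restriction of $A_L$ is dual to the norm map. Hence, by Shapiro's lemma,
\begin{equation}\label{eq.split}
X_K(L)\neq\emptyset\iff\xi_X\circ\Nm_{L/K}=0\ \text{ on }\ \pi_1(\bA'(L)).
\end{equation}
We denote by $\sw(X_K)$ the least $m\geq0$ such that $\xi_X$ vanishes on $\pi_1(\bA'_{m+1}(K))$. It is finite because $\xi_X$ is continuous.

\section{The wild inertia of a torsor}
We now extend the descent datum of $X_K$ to a finite flat groupoid acting on $P$, and extract a numerical invariant from it.

\subsection{The logarithmic groupoid}
Let $L/K$ be separable of degree $e$, and let $h$ be the minimal polynomial of $\varpi$. The polynomial $\varpi^{-e}h(\varpi z)$ is monic over $\OO_L$ and is congruent to $z^e-1$ modulo $\varpi$. Put
\[
R_0:=\spec\bigl(\OO_L[z]/(\varpi^{-e}h(\varpi z))\bigr).
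\]
Let $\so\colon R_0\to U$ be the structure map, and let $\ta\colon R_0\to U$ be given by $\varpi\mapsto\varpi z$. Then $R_0$ is the schematic closure of $\spec(L\otimes_KL)$ in $U\times_SU\times\Gm$, the last coordinate being $z=\ta^*\varpi/\so^*\varpi$. It is a finite flat groupoid on $U$. Its unit section is $\{z=1\}$, and its restriction to the closed point of $U$ is the group $\mu_e$.

\begin{lemma}\label{lem.R0}
\begin{itemize}
\item[(i)] The identity of $A_K$ extends to an isomorphism $\iota\colon\so^*P\to\ta^*P$ over $R_0$. It respects $\NN$, the strata, and the charts \eqref{eq.chart} with their projections to $B$.
\item[(ii)] Let $R_0'$ be the groupoid attached to a finite separable extension $L'\supset L$. There is a natural morphism $R'_0\to R_0$, and it is flat.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Since $z$ is a unit, $\so^*\mm_L$ and $\ta^*\mm_L$ generate the same invertible ideal on $R_0$. So the two pull-backs of the algebra \eqref{eq.chart} coincide inside their common generic fibre, compatibly with the gluing and with the action of $\Lambda$. This gives an isomorphism of formal completions. It is algebraic because both schemes are proper.

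(ii) Let $n=[L':L]$, and let $\varpi'$ be a uniformizer of $L'$ with minimal polynomial $h'$ over $L$. As $\varpi/\varpi'^{\,n}$ is a unit, $z$ is a regular function on $R'_0$; this defines the morphism. Put $\mathsf C=\OO(R_0)\otimes_{\so,\OO_L}\OO_{L'}$. The polynomial $\varpi'^{\,-n}(\ta^*h')(\varpi'z')$ is monic of degree $n$ with coefficients in $\mathsf C$. The quotient of $\mathsf C[z']$ by it surjects onto $\OO(R'_0)$. Both are free of rank $ne$ over $\OO_{L'}$, so they are equal.
\end{proof}

Assume now that $x\in X_K(L)$, and use $x$ to identify $X_L$ with $A_L$. The descent datum is then translation by
\[
c:=\so^*x-\ta^*x\in A_K(L\otimes_KL).
\]
The map $\sigma\mapsto\trop(\sigma x-x)$ is a homomorphism on the absolute Galois group of $K$, and it is trivial on that of $L$. So the order of its image divides $e$, and the image lies in $\Phi_L$. All geometric points of $c$ are therefore integral points of $\NN$.

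It follows that the schematic closure
\[
R\subset R_0\times_{\so,U}\NN
\]
of the graph of $c$ is finite and flat of degree $e$ over $U$. The scheme $R_0\times_U\NN$ is a groupoid acting on $P$, by translation followed by $\iota$. Since $R$ and $R\times_UR$ are flat over $S$, the cocycle condition on the generic fibre shows that $R$ is a subgroupoid.

\subsection{The invariant $w$}
Let $J\subset\OO(R)$ be the ideal of the unit section.

\begin{definition}
The \emph{wild inertia} $I$ is the kernel $\{z=1\}$ of $R\to R_0$. It is a finite subgroup scheme of $\NN$ with trivial generic fibre, and its augmentation ideal is $J_I=J/(z-1)\OO(R)$. We put
\[
w(X_K):=\frac{\ell(J_I)}{[L:K]} .
\]
\end{definition}

\begin{proposition}\label{prop.w}
\begin{itemize}
\item[(i)] The number $w(X_K)$ does not depend on $(L,x)$.
\item[(ii)] If $K'/K$ is tame of degree $n$, then $w(X_{K'})=n\,w(X_K)$.
\item[(iii)] If $X'_K$ is a torsor under $A_K$ with $w(X'_K)=0$, then $w(X_K+X'_K)=w(X_K)$.
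\end{itemize}
\end{proposition}
\begin{proof}
(i) Replacing $x$ by $x+a$, with $a\in A_K(L)=\NN(U)$, adds $\so^*a-\ta^*a$ to $c$. By Lemma~\ref{lem.R0}~(i) this is a section of $\NN$ over $R_0$. So $R$ is unchanged as a scheme over $R_0$ with a unit section. Now enlarge $L$ to $L'$. By Lemma~\ref{lem.R0}~(ii), $R\times_{R_0}R_0'$ is finite and flat over $S$, so it is the groupoid attached to $(L',x)$. Hence $I$ is replaced by $I\otimes_{\OO_L}\OO_{L'}$.

(ii) We may assume that $L\supset K'=K(\pi^{1/n})$. The function $\zeta=\ta^*\pi^{1/n}/\so^*\pi^{1/n}$ on $R_0$ satisfies $\zeta^n=1$. So $\{\zeta=1\}$ is open and closed in $R_0$, and it is the groupoid of $L/K'$. Thus $X_K$ and $X_{K'}$ have the same $I$.

(iii) Choose $L$ splitting both torsors, and let $R'$ be the groupoid of $X'_K$. The morphism of groupoids $R'\to R_0$ has trivial kernel, so it is a monomorphism. Being finite, it is a closed immersion, and it is an isomorphism because $R_0$ is flat with the same generic fibre. So the cocycle of $X'_K$ extends to a section of $\NN$ over $R_0$. Adding this section to $c$ does not change $R$ as a scheme over $R_0$.
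\end{proof}

\begin{remark}
Suppose that $X_K$ is the push-out of a Galois extension $L/K$ along an embedding $\Gamma=\Gal(L/K)\hookrightarrow G(\OO_K)$ which remains injective modulo $\pi$. Then $R=\Gamma\times U$, so $\ell(J_I)=\sum_{i\geq1}(|\Gamma_i|-1)$ and $w(X_K)=\delta(L/K)$. In general $I$ has an infinitesimal part.
\end{remark}

The infinitesimal part is controlled as follows.

\begin{lemma}\label{lem.hopf}
One has $\ell(J_I)\geq(p-1)\,\ell(J_I/J_I^2)$.
\end{lemma}
\begin{proof}
Let $\mathsf A=\OO(I)$. For $i\geq0$, let $\mathsf A[\varpi^i]$ be the ideal killed by $\varpi^i$, and put
\[
\mathsf A_i:=\mathsf A/(\mathsf A[\varpi^i]+\varpi\mathsf A)\cong\varpi^i\mathsf A/\varpi^{i+1}\mathsf A .
\]
Decompose $\mathsf A$ into cyclic modules. One sees that the $\varpi^i$-torsion of $\mathsf A\otimes\mathsf A$ maps to zero in $\mathsf A_i\otimes\mathsf A_i$. Hence $\mathsf A_i$ is a quotient Hopf algebra of $\mathsf A/\varpi\mathsf A$.

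Put $W=J_I/J_I^2$ and $t_i=\dim_k\varpi^iW/\varpi^{i+1}W$. The surjection $\mathsf A\to\mathsf A/J_I^2=\OO_L\oplus W$ shows that the finite group scheme $\spec(\mathsf A_i)$ has tangent space of dimension at least $t_i$. Its order is therefore at least $p^{t_i}\geq1+(p-1)t_i$. We conclude because $\ell(J_I)=\sum_i(\dim_k\mathsf A_i-1)$ and $\ell(W)=\sum_it_i$.
\end{proof}

\section{Regular models}
In this section $L$ is a splitting field of \emph{minimal} degree $e$.

\subsection{Freeness of the action}
Let $H$ be the restriction of $R$ to the closed point of $U$. It is a subgroup scheme of order $e$ of $\NN_k\rtimes\mu_e$, and it acts on $P_0$. Since $G$ is defined over $S$, the group $\mu_e$ acts trivially on $G_k$. Put $H^\circ:=H\cap(G_k\times\mu_e)$.

\begin{lemma}\label{lem.key}
For every $x\in X_K(L)$, the intersection $H\cap(T_k\times\mu_e)$ is trivial.
\end{lemma}
\begin{proof}
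We first show that $H^\circ\to G_k$ is a closed immersion. Let $R^\circ$ be the union of the connected components of $R$ whose closed point lies over $G_k$. Its generic fibre is $\spec(L\otimes_{K'}L)$, where $K'\subset L$ is the field cut out by $\sigma\mapsto\trop(\sigma x-x)$. Let $R^\flat$ be the schematic image of $R^\circ$ in $U\times_SU\times_SG$, so that $\OO(R^\circ)=\OO(R^\flat)[z]$.

The finite flat groupoid $R^\flat$ is the one used by Raynaud. It acts freely on the quasi-projective scheme $G_U$. So the quotient $Y$ exists and $G_U\to Y$ is finite and faithfully flat \cite{Ray}. In particular $Y$ is regular. Its generic fibre is $X_{K'}$, and its reduced special fibre $E$ is irreducible, of some multiplicity $e_0$ over $S$. The pull-back of $E$ to $G_U$ is $(e/e_0)\dv(\varpi)$.

By Lemma~\ref{lem.point}, $X_K$ has a splitting field of degree $e_0$. Hence $e_0=e$ by minimality. So $\so^*\varpi$ and $\ta^*\varpi$ generate the same ideal on $R^\flat\times_UG_U$, and therefore on $R^\flat$. This means that $z\in\OO(R^\flat)$. Thus $R^\circ=R^\flat$, and $H^\circ$ embeds in $G_k$. Moreover $E=G_k/H^\circ$, and $H^\circ$ acts on the conormal sheaf of $E$ through the character $z^{\pm1}$.

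Suppose now that the diagonalizable group $H\cap(T_k\times\mu_e)$ contains a subgroup $\mu$ of prime order $l$. Its image in $T_k$ lifts to a subgroup $\mu_l$ of $T$, hence of $G$, and this subgroup acts on $Y$. Assume that $z$ is trivial on $\mu$. Then $\mu_l$ acts trivially on $E$ and on all the sheaves $\OO_Y(-iE)|_E$. As $\mu_l$ is diagonalizable, it acts trivially on the formal completion of $Y$ along $E$. This is impossible, since it acts freely on $X_{K'}$.

So $z$ is injective on $\mu$, and $\mu=\{(\gamma(z),z):z\in\mu_l\}$ for some $\gamma\in N$. View $\gamma(\varpi)\in T(L)$ as a point of $A_K(L)$, and replace $x$ by $x+\gamma(\varpi)$. This translates $c$ by $\gamma(z)^{-1}$. The new group $H^\circ$ then contains $\{1\}\times\mu_l$, which contradicts the first part of the proof.
\end{proof}

\begin{proposition}\label{prop.free}
The action of $R$ on $P$ is free, \emph{i.e.}, $R\times_UP\to P\times_SP$ is a closed immersion.
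\end{proposition}
\begin{proof}
The morphism is finite, so it suffices to show that the stabilizer, a finite group scheme over $P$, is trivial. By Nakayama's lemma this can be checked at the closed points $y$ of $P$. These lie in $P_0$. Let $(a,z)$ be a point of $H$, with values in an Artin local $k$-algebra, which fixes $y$. By (P2) and Lemma~\ref{lem.R0}~(i), $a$ lies in $G_k$. The projection to $B_k$ of a chart containing $y$ is $G_k$-equivariant and $\mu_e$-invariant. Hence $a$ lies in $T_k$, and Lemma~\ref{lem.key} applies.
\end{proof}

\subsection{Construction of the models}

\begin{theorem}\label{thm.model}
The quotient $X:=P/R$ is a projective regular model of $X_K$ on which $G$ acts, and $q\colon P\to X$ is finite flat of degree $e$. Moreover:
\begin{itemize}
\item[(i)] $X_k=eF$ with $F=P_0/H$. The divisor $D:=X_{k,\mathrm{red}}$ has strict normal crossings, and $q^*D=P_{\mathrm{red}}$.
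\item[(ii)] The integer $e$ is the index of $X_K$.
\item[(iii)] The model $X$ depends only on $\Sigma$, and not on the pair $(L,x)$.
\end{itemize}
\end{theorem}
\begin{proof}
By Proposition~\ref{prop.free} and \cite{Ray}, the quotient exists and $q$ is finite and faithfully flat of degree $e$. Hence $X$ is proper and flat over $S$, and it is regular because $P$ is. The norm of an ample sheaf on $P$ is ample on $X$. The generic fibre is $X_K$ by descent. The action of $G$ commutes with that of $R$, so it descends.

The divisor $P_0$ is stable under $R$, so it descends to a Cartier divisor $F=P_0/H$. Since $q^*X_k=eP_0$, we get $X_k=eF$. The components of $P_{\mathrm{red}}$ in one $\Phi_L$-orbit are disjoint by condition (a). Their sum is stable under $R$ by (P2) and Lemma~\ref{lem.R0}~(i), so it descends to a Cartier divisor on $X$. By (P1) and flat descent, all intersections of the resulting divisors are regular of the expected codimension. This proves (i). The degree of every closed point of $X_K$ is divisible by $e$ because $F$ is Cartier, and (ii) follows.

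For (iii), let $X^\circ:=q(\NN)$, so that $q^{-1}(X^\circ)=\NN$. The closed points of $X^\circ$ in $X_k$ are those which lie on a single component, of multiplicity $e$. Let $(L',x')$ be another pair with $[L':K]=e$. Near the specialization of $x'$, the function $\pi$ is a unit times a product $\prod u_i^{ea_i}$ with $a_i\geq1$. Taking valuations shows that $x'$ specializes into $X^\circ$. Thus $x'-x$ is an integral point of $\NN$, and $\trop(x'-x)\in\Phi_L$. Let $L''/K$ be a Galois extension containing $L$ and $L'$. By (P4), the two models have the same normalization in $X_{L''}$. Each of them is the quotient of this normalization by $\Gal(L''/K)$.
\end{proof}

To pass to tame reduction we argue as Bellardini and Smeets \cite{BS}. We use the following form of Gabber's modification theorem (\cite{ILO}, VIII, 1.1 and 5.6.1, with VI, 3.2). Let a finite group act tamely and generically freely on a projective log regular $S$-scheme. Then there is an equivariant projective modification with log regular quotient, which is an isomorphism where the log structure is trivial and the action is free.

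\begin{corollary}\label{cor.tame}
Let $A_K$ be tamely ramified, and not necessarily semistable. Then $X_K$ has a projective regular model whose reduced special fibre has strict normal crossings.
\end{corollary}
\begin{proof}
Let $K_1/K$ be a tame extension, with group $\Gamma$, over which $A_K$ is semistable. Choose the polarization over $K$ and choose $\Sigma$ invariant under $\Gamma$. By Theorem~\ref{thm.model}~(iii), the action of $\Gamma$ on $X_{K_1}$ extends to its model. This model is log regular by (i). The action is tame, and it is free on the generic fibre. Gabber's theorem therefore gives a projective log regular model of $X_K$. We resolve it by log blow-ups (\cite{Ka}, 10.4; \cite{Ni}, \S~5), which do not change the generic fibre.
\end{proof}

\subsection{The dualizing sheaf}\label{sec.dual}
Put $w=w(X_K)$ and $\chi:=e-1+ew$.

\begin{theorem}\label{thm.can}
As a section of $\omega_{X/S}$, the form $\omega$ has divisor $(1+w)X_k-D$.
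\end{theorem}
\begin{proof}
Let $\rho=\ell(J/J^2)$. Since $P\times_XP=R\times_UP$, we have $\Omega_{P/X}=(J/J^2)\otimes\OO_P$. So the different of $q$ is $\rho P_0$. By (P3), the divisor of $\omega$ in $\omega_{P/S}$ is $(d_L+1)P_0-P_{\mathrm{red}}$. Therefore
\[
q^*\dv(\omega)=(d_L+1-\rho)P_0-P_{\mathrm{red}},
\]
and it remains to prove that $ew=d_L-e+1-\rho$.

The determinant of $z-1$ on the free module $J$ is $\prod_{\sigma\neq1}(\sigma\varpi/\varpi-1)$, where $\sigma$ runs over the $K$-embeddings of $L$ in $\overline K$. Hence $\ell(J/(z-1)J)=d_L-e+1$. Next, $\Ann(z-1)=\Ann(J)$, as one checks on the generic fibre. So
\[
(z-1)\OO(R)/(z-1)J\cong\OO(R)/(J+\Ann J).
\]
The morphism $q$ is a local complete intersection, hence so is $R\to U$. By Tate's theorem on the congruence ideal (see \cite{dSRS}), the module on the right then has length $\ell(J/J^2)=\rho$. Subtracting, we get $\ell(J_I)=d_L-e+1-\rho$.
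\end{proof}

We also need the Jacobian ideal of $X^\circ$. The action of $G$ gives a map $\Omega_{X/S}\to\omega_G\otimes\OO_X$, which is an isomorphism on $X_K$. Let $\CC$ be its cokernel. For $y\in X(\OO_L)$, let $G_y\subset G_U$ be the stabilizer of $y$, with augmentation ideal $J_y$. Then $J_y/J_y^2=y^*\CC$.

\begin{lemma}\label{lem.jac}
Let $E$ be a component of $D\cap X^\circ$.
\begin{itemize}
\item[(i)] There are integers $j$ and $b$ with $j-b=\chi$ such that, at every point of $E$, one has $\Fitt_g(\Omega_{X/S})=\OO(-jE)$ and $\Fitt_0(\CC)=\OO(-bE)$.
\item[(ii)] Let $y$ be a point with values in a separable extension of degree $e$, specializing into $E$. Then $G_y$ is finite, $\ell(J_y)\leq\chi$, and $b\leq1+ew/(p-1)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Both ideals have this form at a general point of $E$. They are invariant under $G(\OO_K)$, which is transitive on $E(k)$. The image of $\bigwedge^g\Omega_{X/S}$ in $\omega_{X/S}$ is $\omega_{X/S}(-jE)$, and its image in $\OO_X\omega$ is $\OO(-bE)\omega$. These are the same subsheaf of the sheaf of rational forms. So $j-b=\ord_E(\omega)$, which equals $\chi$ by Theorem~\ref{thm.can}.

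(ii) By Theorem~\ref{thm.model}~(iii) we may assume that $y=x$. Then $G_x$ is the subscheme $\{\so=\ta\}$ of $R^\circ$, which is defined by $\varpi(z-1)$. The ideal $(z-1)\OO(R)$ is free of rank $e-1$ over $\OO_L$. Hence $\ell(J_x)\leq\ell(J_I)+e-1=\chi$. The image of this ideal in $J/J^2$ is cyclic, so
\[
b=\ell(J_x/J_x^2)\leq1+\ell(J_I/J_I^2).
\]
Now apply Lemma~\ref{lem.hopf}.
\end{proof}

\begin{corollary}\label{cor.small}
For every $\varepsilon>0$, the torsor $X_K$ has a splitting field $L'$ with $\delta(L'/K)\leq\frac{p}{p-1}\,w+\varepsilon$.
\end{corollary}
\begin{proof}
Apply Lemmas~\ref{lem.point} and~\ref{lem.jac} to the component through $x$. We obtain a splitting field $L'$ with
\[
\delta(L'/K)=\frac{j-e+1}{e}=w+\frac be\leq\frac p{p-1}\,w+1 .
\]
Now use this inequality over a tame extension $K'$ of large degree $n$. We conclude because $w(X_{K'})=nw$ and $\delta(L'/K')=n\,\delta(L'/K)$.
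\end{proof}

\section{Comparison with Shafarevich's pairing}\label{sec.comp}
We keep the notation $e$, $w$, $\chi$ and $X$. Sets of points over $\OO_K/\pi^n$ are regarded as perfect $k$-varieties by means of the Greenberg functor, and dimensions are taken in this sense.

\subsection{The splitting polynomials}
Let $\EE_n$ be the set of residues modulo $\pi^n$ of the Eisenstein polynomials of degree $e$. It has dimension $e(n-1)$. Every $h\in\EE_n$ has a separable lift, and such a lift defines an extension $L_h/K$.

\begin{theorem}\label{thm.mass}
For $n$ large, the condition $\xi_X\circ\Nm_{L_h/K}=0$ does not depend on the lift of $h$. It defines a non-empty constructible subset $\ZZ_n\subset\EE_n$ of codimension $ew$.
\end{theorem}
\begin{proof}
By \eqref{eq.split}, the condition means that $X_K(L_h)\neq\emptyset$. Put $\mathsf B_h=(\OO_K/\pi^n)[Z]/(h)$ and
\[
\WW_n:=\{(h,y):h\in\EE_n,\ y\in X(\mathsf B_h)\}.
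\]
We compute the dimension of $\WW_n$ in two ways. For $n\geq2$, the valuation argument of Theorem~\ref{thm.model}~(iii) shows that $y$ factors through $X^\circ$, and that a local equation of $D$ pulls back to a generator of the maximal ideal of $\mathsf B_h$.

Consider an open subset of $X^\circ$ on which $D$ has an equation $u$, and on which there are functions $x_1,\dots,x_g$ restricting to \'etale coordinates on $D$. If $y$ lands in this subset, there are unique polynomials $Q_i$ of degree $<e$ over $\OO_K/\pi^n$ with $y^*x_i=Q_i(y^*u)$.

Conversely, fix $(Q_i)$ and a closed point of $D$ at which $x_i=Q_i(0)$ for all $i$. There are finitely many such points, and at least one for general $(Q_i)$. Near such a point, the equations $\pi^n=x_i-Q_i(u)=0$ define a truncated discrete valuation ring of length $en$. A pair $(h,y)$ with these data amounts to the choice of a generator $Z$ of its maximal ideal. Hence
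\begin{equation}\label{eq.dimW}
\dim\WW_n=eng+en-1 .
\end{equation}

Now fix $h$ and a separable lift, and put $L=L_h$ and $\nu=en$. The fibre of $\WW_n$ over $h$ is $X(\OO_L/\varpi^\nu)$. Consider the part of it which specializes into a given component $E$, with $j$ and $b$ as in Lemma~\ref{lem.jac}. We take $n$ so large that $\nu>2j+2\chi$ for all $E$.

Formally $X$ is defined by one equation in $g+1$ variables, and the gradient of this equation has valuation exactly $j$ at the points considered. By Hensel's lemma, a solution modulo $\varpi^\nu$ is congruent modulo $\varpi^{\nu-j}$ to a true solution. Conversely, any tuple congruent to a true solution modulo $\varpi^{\nu-j}$ is a solution modulo $\varpi^\nu$. So the fibre over $h$ is non-empty if and only if $L$ splits $X_K$. This proves the independence of the lift, and shows that $\ZZ_n$ is the image of $\WW_n$.

It also shows that our part of the fibre maps onto the corresponding part of the image of $X(\OO_L)$ in $X(\OO_L/\varpi^{\nu-j})$, with fibres of dimension $(g+1)j$. Since $X_K(L)$ is a torsor under $\NN(\OO_L)$, this image is a finite union of orbits of the group $G(\OO_L/\varpi^{\nu-j})$, which has dimension $g(\nu-j)$. The stabilizers are the groups $G_y(\OO_L/\varpi^{\nu-j})$, with $y\in X(\OO_L)$.

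By Lemma~\ref{lem.jac}, $\varpi^\chi$ kills $J_y$. As $\nu-j\geq2\chi$, every homomorphism $\OO(G_y)\to\OO_L/\varpi^{\nu-j}$ of $\OO_L$-algebras kills $J_y^2$. So the stabilizer is $\Hom(J_y/J_y^2,\OO_L/\varpi^{\nu-j})$, and it has dimension $b$. Every non-empty fibre of $\WW_n\to\EE_n$ thus has dimension
\[
(g+1)j+g(\nu-j)-b=eng+\chi .
\]
With \eqref{eq.dimW} we find $\dim\ZZ_n=en-1-\chi$. The codimension is $\chi+1-e=ew$.
\end{proof}

\subsection{The Swan conductor}
Put $m=\sw(X_K)$.

\begin{lemma}\label{lem.upper}
One has $w\leq m$.
\end{lemma}
\begin{proof}
The norm extends to a homomorphism from the Weil restriction of $G'_{\OO_L}$ to $G'$, whose formation commutes with base change (\cite{SGA4}, XVII, 6.3). By the definition of $m$, the character $\xi_X\circ\Nm_{L/K}$ is the composite
\[
\pi_1(\bA'(L))\twoheadrightarrow\pi_1\bigl(G'(\OO_L/\pi^{m+1})\bigr)\longrightarrow\pi_1\bigl(G'(\OO_K/\pi^{m+1})\bigr)\longrightarrow\Q/\Z .
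\]
So its vanishing depends only on the $\OO_K$-algebra $\OO_L/\pi^{m+1}$. Hence $\ZZ_n$ is a non-empty union of fibres of $\EE_n\to\EE_{m+1}$. These have codimension $em$, and Theorem~\ref{thm.mass} gives $ew\leq em$.
\end{proof}

The next lemma rests on the usual estimate for the norm of a formal group (\cite{SeL}, V, \S~3; \cite{Ha}).

\begin{lemma}\label{lem.lower}
Every splitting field $L$ of $X_K$ satisfies $\delta(L/K)\geq(1-1/p)\,m$.
\end{lemma}
\begin{proof}
Let $\widetilde L/K$ be the Galois closure of $L$, with group $\Gamma$ and Herbrand function $\psi$. Let $u\geq0$ be the largest break of $\Gamma$ in the upper numbering, with $u=0$ in the tame case. We claim that $m\leq u$.

Suppose that $m>u$. We show that the norm maps $\bA'_{\psi(m)}(\widetilde L)$ into $\bA'_m(K)$ and induces an isomorphism
\begin{equation}\label{eq.graded}
\bA'_{\psi(m)}(\widetilde L)/\bA'_{\psi(m)+1}(\widetilde L)\stackrel\sim\longrightarrow\bA'_m(K)/\bA'_{m+1}(K).
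\end{equation}
The group $\Gamma$ is solvable and Herbrand functions are transitive, so we may assume that $\Gamma$ is cyclic of prime order $l$. Then $\psi(m)=u+l(m-u)\geq m+1$. By \cite{SeL}, V, \S~3,
\[
\Tr\bigl(\mm_{\widetilde L}^{\psi(m)}\bigr)=\mm_K^m,\qquad\Tr\bigl(\mm_{\widetilde L}^{\psi(m)+1}\bigr)=\mm_K^{m+1}.
\]
Let $y$ be a point of the formal group of $G'$ with coordinates in $\mm_{\widetilde L}^{\psi(m)}$. Expand the formal sum of the conjugates of $y$, and group the monomials into $\Gamma$-orbits. The linear terms give $\Tr(y)$. A free orbit of degree at least $2$ contributes to $\Tr(\mm_{\widetilde L}^{2\psi(m)})\subset\mm_K^{m+1}$. A fixed monomial is a norm, and it lies in $\mm_K^{\psi(m)}\subset\mm_K^{m+1}$. This proves \eqref{eq.graded}.

Since $m\geq1$, the character $\xi_X$ induces a non-zero character of the fundamental group of the right side of \eqref{eq.graded}. So $\xi_X\circ\Nm_{\widetilde L/K}\neq0$, which contradicts \eqref{eq.split}. The claim follows.

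Finally, $[L:K]\,\delta(L/K)$ is the Swan conductor of the permutation representation of $\Gamma$ on the embeddings of $L$. It equals $\int_0^\infty([L:K]-o(r))\,dr$, where $o(r)$ is the number of orbits of $\Gamma^r$. For $0<r<u$, the group $\Gamma^r$ is a non-trivial normal $p$-subgroup. Its orbits then have a common size, which is at least $p$. Hence $\delta(L/K)\geq(1-1/p)u$.
\end{proof}

\begin{theorem}\label{thm.bounds}
One has $(1-1/p)^2\,m\leq w\leq m$ and $p^{2gm}w\in\Z$.
\end{theorem}
\begin{proof}
The inequalities follow from Lemma~\ref{lem.upper}, Lemma~\ref{lem.lower} and Corollary~\ref{cor.small}.

Since $p^m\bA'_1(K)\subset\bA'_{m+1}(K)$, the character $p^m\xi_X$ factors through $\pi_1(G'_k)$. Multiplication by $p^m$ is an isogeny of the semi-abelian variety $G'_k$, so it is injective on $\pi_1(G'_k)$. Hence $p^m\xi_X=p^m\xi_1$ for some character $\xi_1$ of $\pi_1(G'_k)$. By duality we can write $X_K=X_K^0+X_K^1$, with $p^m[X^0_K]=0$ and $\sw(X^1_K)=0$.

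By Lemma~\ref{lem.upper} we have $w(X_K^1)=0$, and so $w=w(X^0_K)$ by Proposition~\ref{prop.w}~(iii). Multiplication by $p^m$ induces a finite flat morphism $X^0_K\to A_K$ of degree $p^{2gm}$. So the index $e_0$ of $X^0_K$ divides $p^{2gm}$. By Theorem~\ref{thm.model}~(ii), $X^0_K$ has a splitting field of degree $e_0$. Therefore $e_0w\in\Z$.
\end{proof}

\begin{corollary}\label{cor.dcc}
Fix $g$, and let $p$, $K$, $A_K$ and $X_K$ vary, with $A_K$ semistable. The set of the numbers $w(X_K)$ satisfies the descending chain condition.
\end{corollary}
\begin{proof}
Let $w_1>w_2>\cdots$ be an infinite sequence of such numbers. The corresponding Swan conductors are at most $4w_1$, so we may assume that they all equal some $m$. For $i\geq2$ we then have
\[
(1-1/p_i)^2\,m\leq w_i\leq w_2<m .
\]
This bounds the characteristics $p_i$. So the $w_i$ lie in $[0,m]$ and have bounded denominators, which is absurd.
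\end{proof}

\section{Pluricanonical systems of abelian fibrations}
Let $f\colon V\to C$ be a morphism from a smooth projective $k$-variety onto a smooth curve of genus $\gamma$. We assume that its generic fibre is a torsor under an abelian variety $A$ of dimension $g$ which is tamely ramified at every point of $C$. Fix a non-zero invariant $g$-form $\eta$ on $A$, and view it as a rational section of $\omega_{V/C}$.

\subsection{The canonical bundle formula}
For a closed point $t\in C$, let $K$ be the completion of $k(C)$ at $t$, and let $X_K$ be the generic fibre over $K$. Let $K_1/K$ be the smallest extension over which $A$ is semistable. We attach to $t$ the following numbers:
\begin{itemize}
\item the degree $n_t=[K_1:K]$;
\item the index $e_t$ of $X_{K_1}$, and $w_t=w(X_{K_1})$;
\item $\lambda_t=v(\eta/\omega)\in n_t^{-1}\Z$, where $\omega$ is a N\'eron differential of $A_{K_1}$ and $v(\pi)=1$.
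\end{itemize}
The integer $n_t$ is the order of the semisimple part of the local monodromy, whose characteristic polynomial has degree $2g$ and integer coefficients. So $n_t$ divides $n(g):=\mathrm{lcm}\{d:\varphi(d)\leq2g\}$, with $\varphi$ Euler's function. The sum $\lambda=\sum_t\lambda_t$ is the degree of the Hodge bundle on a cover of $C$ where $A$ is semistable, divided by the degree of the cover. It is non-negative (\cite{FC}, V, \S~2).

\begin{theorem}\label{thm.cbf}
There are numbers $\beta_t\in(0,1]$ with $n_t!\,\beta_t\in\Z$ such that, for every $r\geq1$,
\[
f_*\omega_V^{\otimes r}\cong\OO_C\Bigl(rK_C+\sum_t\lfloor r(\lambda_t+b_t)\rfloor\,t\Bigr),\qquad b_t:=1-\frac{\beta_t}{e_t}+\frac{w_t}{n_t} .
\]
One has $\beta_t=1$ if $A$ is semistable at $t$, and $b_t=0$ for almost all $t$.
\end{theorem}
\begin{proof}
Fix $t$ and omit it from the notation. By a divisor $E$ over $X_K$ we mean a component of the special fibre of a normal model of $X_K$. Let $\mu(E)$ be its multiplicity, and let $\ord_E(\eta)$ be the order of $\eta$ in the relative dualizing sheaf.

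Let $a$ be the minimum of $\ord_E(\eta)/\mu(E)$ over the components of $f^{-1}(t)$. The $r$-canonical forms on the generic fibre are the multiples of $\eta^{\otimes r}$. So the stalk of $f_*\omega_{V/C}^{\otimes r}$ at $t$ is generated by $\pi^{-\lfloor ra\rfloor}\eta^{\otimes r}$, and we must show that $a=\lambda+b$. Since $V$ is regular, its discrepancies are non-negative. Hence $a\leq\ord_E(\eta)/\mu(E)$ for \emph{every} divisor $E$ over $X_K$.

We use the weight $\wt(E):=(\ord_E(\eta)+1)/\mu(E)$ of Musta\c t\u a and Nicaise \cite{MN}. Let $E_1$ be a divisor over $X_{K_1}$ lying above $E$, with its weight computed relative to $\OO_{K_1}$. Both $K_1/K$ and the extension of the local rings of $E$ and $E_1$ are tame, so their different exponents are their ramification indices minus one. This gives
\[
\wt(E_1)-1=n\,(\wt(E)-1).
\]
By Theorem~\ref{thm.can}, every component of the special fibre of the model of $X_{K_1}$ has weight $1+w+n\lambda$. A regular scheme with a strict normal crossings divisor is log canonical, so no divisor over $X_{K_1}$ has smaller weight. Thus
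\[
\wt(E)\geq\tau:=1+\frac wn+\lambda\quad\text{for all }E .
\]
Equality holds for the divisor $E_0$ lying below a component of multiplicity $e$, and $\mu(E_0)\leq ne$.

Let $E$ be a component of $f^{-1}(t)$ computing $a$. Then
\[
\tau-\frac1{\mu(E)}\leq\wt(E)-\frac1{\mu(E)}=a\leq\tau-\frac1{\mu(E_0)}\leq\tau-\frac1{ne} .
\]
In particular $\mu(E)\leq ne$. By Lemma~\ref{lem.point}, $X_K$ has a zero-cycle of degree $\mu(E)$, and so does $X_{K_1}$. Hence $\mu(E)=ie$ with $1\leq i\leq n$. Put $\beta:=e(\tau-a)$, so that $a=\lambda+b$. The inequalities above give $0<\beta\leq1$. Since $e\tau\in n^{-1}\Z$ and $ea\in i^{-1}\Z$, we have $n!\,\beta\in\Z$.

If $n=1$, this forces $\beta=1$. For almost all $t$ we also have $e=1$ and $w=0$, so that $b=0$.
\end{proof}

\subsection{The Iitaka fibration}
The last step is the standard passage from the descending chain condition to a uniform bound, as in \cite{FM}.

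\begin{theorem}\label{thm.iitaka}
Put $\theta:=2\gamma-2+\lambda+\sum_tb_t$. Then $\kappa(V)=1$ if and only if $\theta>0$. There is an integer $M(g)$, depending only on $g$, such that in this case $f_*\omega_V^{\otimes r}$ is very ample for every positive multiple $r$ of $M(g)$.
\end{theorem}
\begin{proof}
The first assertion is immediate from Theorem~\ref{thm.cbf}. For fixed $g$, the numbers $n_t$ and $\beta_t$ range over finite sets. So, by Corollary~\ref{cor.dcc}, the $b_t$ lie in a subset of $\R_{\geq0}$ which depends only on $g$ and satisfies the descending chain condition. The same is true of $\lambda\in n(g)^{-1}\Z_{\geq0}$. Finite sums of elements of such a set again satisfy the condition, and $\theta+2$ is such a sum. Hence there is $\epsilon=\epsilon(g)>0$ such that $\theta>0$ implies $\theta\geq\epsilon$, and $b_t>0$ implies $b_t\geq\epsilon$.

Assume that $\theta>0$, and let $r$ be a multiple of $n(g)$. Then each $r\lambda_t$ is an integer. At most $(\theta+2)/\epsilon$ of the $b_t$ are non-zero, so
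\[
\deg f_*\omega_V^{\otimes r}\geq r\theta-\frac{\theta+2}\epsilon .
\]
Since $2\gamma+1\leq\theta+3$, this degree is at least $2\gamma+1$ as soon as $r\geq1+4/\epsilon+2/\epsilon^2$. The invertible sheaf $f_*\omega_V^{\otimes r}$ is then very ample. We take for $M(g)$ any multiple of $n(g)$ above this bound.
\end{proof}

As $\mathrm H^0(V,\omega_V^{\otimes r})=\mathrm H^0(C,f_*\omega_V^{\otimes r})$, this proves Theorem~C.

\begin{remark}
For $g=1$, Raynaud's formula (\cite{BT}, \S~2.3) writes $w$ as a finite sum of terms $1-p^{-i}$. We do not know whether such a formula of Hasse--Arf type holds for $g>1$. Theorem~\ref{thm.bounds} takes its place in the proof above.
\end{remark}

\begin{thebibliography}{99}
\bibitem{SGA4} M.~Artin, A.~Grothendieck, J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, tome~3, Lecture Notes in Math. 305, Springer, 1973.
\bibitem{Beg} L.~B\'egueri, \emph{Dualit\'e sur un corps local \`a corps r\'esiduel alg\'ebriquement clos}, M\'em. Soc. Math. France 4 (1980).
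\bibitem{BS} A.~Bellardini, A.~Smeets, \emph{Logarithmic good reduction of abelian varieties}, Math. Ann. 369 (2017).
\bibitem{Ben} M.~Benozzo, \emph{On the canonical bundle formula in positive characteristic}, arXiv:2305.19841.
\bibitem{Ber} A.~Bertapelle, \emph{Local flat duality of abelian varieties}, Manuscripta Math. 111 (2003).
\bibitem{BT} A.~Bertapelle, J.~Tong, \emph{On torsors under elliptic curves and Serre's pro-algebraic structures}, arXiv:1204.2805.
\bibitem{Bes} M.~Bester, \emph{Local flat duality of abelian varieties}, Math. Ann. 235 (1978).
\bibitem{BM} E.~Bombieri, D.~Mumford, \emph{Enriques' classification of surfaces in char.~$p$, II}, in: Complex analysis and algebraic geometry, Iwanami Shoten, 1977.
\bibitem{dSRS} B.~de~Smit, K.~Rubin, R.~Schoof, \emph{Criteria for complete intersections}, in: Modular forms and Fermat's last theorem, Springer, 1997.
\bibitem{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
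\bibitem{FM} O.~Fujino, S.~Mori, \emph{A canonical bundle formula}, J. Differential Geom. 56 (2000).
\bibitem{GL} O.~Gabber, R.~Lodh, \emph{Cohomological flatness over discrete valuation rings: numerical and logarithmic criteria}, arXiv:2403.01831.
\bibitem{Ha} M.~Hazewinkel, \emph{Norm maps for formal groups I}, J. Algebra 32 (1974).
\bibitem{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).
\bibitem{Ka} K.~Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).
\bibitem{KS} K.~Kato, T.~Saito, \emph{On the conductor formula of Bloch}, Publ. Math. IH\'ES 100 (2004).
\bibitem{KU} T.~Katsura, K.~Ueno, \emph{On elliptic surfaces in characteristic $p$}, Math. Ann. 272 (1985).
\bibitem{Ku} K.~K\"unnemann, \emph{Projective regular models for abelian varieties, semistable reduction, and the height pairing}, Duke Math. J. 95 (1998).
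\bibitem{LLR} Q.~Liu, D.~Lorenzini, M.~Raynaud, \emph{N\'eron models, Lie algebras, and reduction of curves of genus one}, Invent. Math. 157 (2004).
\bibitem{Mc} W.~McCallum, \emph{Tate duality and wild ramification}, Math. Ann. 288 (1990).
\bibitem{MN} M.~Musta\c t\u a, J.~Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).
\bibitem{Ni} W.~Nizio\l, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. 15 (2006).
\bibitem{OAI} OpenAI, \emph{Uniform pluricanonical Iitaka fibrations}, preprint, 2026, github.com/openai/math.
\bibitem{Ray} M.~Raynaud, \emph{Passage au quotient par une relation d'\'equivalence plate}, in: Proceedings of a conference on local fields (Driebergen, 1966), Springer, 1967.
\bibitem{SeP} J.-P.~Serre, \emph{Groupes proalg\'ebriques}, Publ. Math. IH\'ES 7 (1960).
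\bibitem{SeL} J.-P.~Serre, \emph{Corps locaux}, Hermann, 1962.
\bibitem{SeM} J.-P.~Serre, \emph{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris 286 (1978).
\bibitem{Su} T.~Suzuki, \emph{Grothendieck's pairing on N\'eron component groups: Galois descent from the semistable case}, arXiv:1410.3046.
\bibitem{Wi} J.~Witaszek, \emph{On the canonical bundle formula and log abundance in positive characteristic}, arXiv:1711.04380.
\bibitem{Ya} T.~Yasuda, \emph{Motivic versions of mass formulas by Krasner, Serre and Bhargava}, arXiv:2408.13481.
\end{thebibliography}

\end{document}
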